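\documentclass[12pt]{article}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}
\usepackage[margin=3cm]{geometry}

\newtheorem{thm}{Theorem}
\newtheorem{lem}{Lemma}

\renewcommand{\P}{\mathbb{P}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\Arm}{\mathcal{A}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\lr}{\leftrightarrow}
\newcommand{\eps}{\varepsilon}

\title{Profile of a critical planar percolation cluster}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The sites of a critical percolation cluster at chemical distance $t$ from the origin form the $t$-th generation of a critical epidemic. For site percolation on the triangular lattice, we prove a local limit theorem for the chemical distance. It establishes Grassberger's scaling law for the probability that a given site belongs to a given generation, with regularly varying normalisations. In particular, the mean size of generation $t$ is regularly varying with index $43/(24\beta)-1$, where $\beta$ is the chemical distance exponent. As an application, the volume of a ball in the $\mathrm{CLE}_6$ gasket is an absolutely continuous function of its radius, and its derivative is the scaling limit of the discrete spheres. This refines the metric scaling limit of \DJ ankovi\'c, Markering, Miller and Yuan \cite{DMMY}.
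\end{abstract}

\textit{Classification MSC:} 60K35; 82B43; 60F05

\section{Introduction}

Our aim is to determine how many sites of a critical planar percolation cluster lie at graph distance exactly $t$ from a given one. Write $D$ for the graph distance between open sites, also called the \textit{chemical distance}, and let $B_t$ and $S_t$ be the ball and the sphere of radius $t$ about the origin. As for trees, we call the sequence $(|S_t|)_{t\geq0}$ the \textit{profile} of the cluster.

The question comes from the study of epidemics with immunisation, in which $S_t$ is the set of individuals infected at time $t$. Grassberger \cite{G83} formulated scaling laws for this process at criticality. In the form given in \cite[equation (1)]{G99}, and with the known planar exponents inserted, the prediction is that
\begin{equation}\label{eq:Grassberger}
\P(D(0,x)=t)\approx t^{-1-\frac{5}{24\beta}}\,\phi\big(x/t^{1/\beta}\big),
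\qquad\text{and so}\qquad
\E|S_t|\approx t^{\frac{43}{24\beta}-1}.
\end{equation}
Here $\phi$ is a scaling function and $\beta$ is the chemical distance exponent, often denoted $d_{\min}$, whose numerical value is about $1.13$.

The rigorous results concern the macroscopic size of $D$. Aizenman and Burchard \cite{AB} and Damron, Hanson and Sosoe \cite{DHS} obtained bounds which amount to $1<\beta<4/3$. Building on the construction of the geodesic $\mathrm{CLE}_6$ metric \cite{AMY,MY}, \DJ ankovi\'c, Markering, Miller and Yuan \cite{DMMY} recently proved that $\beta$ exists on the triangular lattice, and that large clusters converge as measured metric spaces. Such a convergence describes balls, but not individual spheres. It would allow $\E|S_t|$ to oscillate wildly with $t$, and the limiting volume to be a singular function of the radius. The latter does happen for some self-similar random trees, as shown by Haas \cite{H04} and Ged \cite{Ged}.

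We prove \eqref{eq:Grassberger} on the triangular lattice, pointwise in $x$ and $t$, with a continuous function $\phi$ and with the powers of $t$ replaced by regularly varying functions of the same indices (Theorem \ref{thm:law}). In particular,
\[
\frac{t\,\E|S_t|}{\E|B_t|}\longrightarrow\frac{43}{24\beta}\qquad\text{as }t\to\infty .
\]
We also show that spheres of nearby radii have nearly the same size in the same configuration (Theorem \ref{thm:spheres}), and that the profile of a large cluster converges to a profile of the $\mathrm{CLE}_6$ gasket (Theorem \ref{thm:profile}). The convergence theorem of \cite{DMMY} is used as an input. We do not compute $\beta$ or $\phi$, and we do not address the continuity of the random limiting profile.

In a tree, a distance is a sum of independent contributions along one path. In a cluster it is a minimum over many paths. We recover some additivity from pieces of the cluster that are attached to the rest by only two sites, which we call beads. A Fourier estimate, under a law biased by tagged pivotal sites, shows that the length of a bead has a smooth component. A near-critical perturbation then shows that all long paths go through such beads. To pass from mean values to the random profile, we estimate a second moment over pairs of tagged points after a truncation. Tagged pairs were used for profiles of trees in \cite{H04}, and combined with a truncation in \cite{Ged}. The counting argument in Lemma \ref{lem:pinch} is of the type of Kesten's pattern theorem \cite{K63}.

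Section \ref{sec:prelim} collects the facts on percolation that we need. Section \ref{sec:reg} shows that the law of $D(0,x)$ is regular down to the lattice scale. It has three subsections, containing the statement, the tools and the proof. In Section \ref{sec:approx} we compare nearby spheres. Section \ref{sec:law} proves the scaling law, and Section \ref{sec:CLE} treats the gasket. Two auxiliary lemmas are proved in the Appendix.

\section{Preliminaries}\label{sec:prelim}

\paragraph{The chemical distance.}
We identify the triangular lattice with $\Z^2$, the neighbours of $x$ being $x\pm(1,0)$, $x\pm(0,1)$ and $x\pm(1,-1)$. Sites are open or closed independently with probability $1/2$. With $|\cdot|$ the supremum norm, let
\[
\Lambda_n(z)=\{x:|x-z|\leq n\},\qquad A_z(m,n)=\Lambda_n(z)\setminus\Lambda_m(z),
\]
and $\partial\Lambda_n(z)=\{x:|x-z|=n\}$. Radii are rounded down to integers, and $z$ is omitted when it is $0$. A \textit{crossing} of an annulus, or \textit{arm}, is a self-avoiding path in it from its innermost to its outermost layer.

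For $\Omega\subset\Z^2$, let $D_\Omega(x,y)$ be the least length of an open path from $x$ to $y$ in $\Omega$, or $\infty$ if there is none, and let $D=D_{\Z^2}$. Functions of a distance are understood to vanish at $\infty$. Thus $S_t=\{x:D(0,x)=t\}$ and $B_t=\{x:D(0,x)\leq t\}$.

\paragraph{Arm events.}
We use the RSW, FKG and BK inequalities freely; see \cite{N08}. Let $\pi_1(n)=\P(0\lr\partial\Lambda_n)$, and let $\pi_1(m,n)$ be the probability of an open crossing of $A(m,n)$. Let $\Arm_z(m,n)$ be the event that $A_z(m,n)$ has four arms of alternating colours, $\pi_4(m,n)$ its probability, and $\pi_4(n)=\pi_4(0,n)$. Arm events in an empty annulus are certain.

For $j\in\{1,4\}$ and $l\leq m\leq n$ one has the quasi-multiplicativity $\pi_j(l,n)\asymp\pi_j(l,m)\pi_j(m,n)$ \cite{K87,N08}. The exponents are $5/48$ and $5/4$ \cite{LSW,SW}, so that for $1\leq m\leq n$,
\begin{equation}\label{eq:arms}
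c(m/n)^{1/8}\leq\pi_1(m,n)\leq C(m/n)^{c},\qquad \pi_4(m,n)\geq c(m/n)^{3/2}.
\end{equation}
By the ratio limit theorem of \cite{GPS13}, $\pi_1$ is regularly varying. Hence
\[
\chi(n):=n^2\pi_1(n)^2
\]
is regularly varying with index $43/24$.

We also need a standard consequence of quasi-multiplicativity. Let $s\leq n$ and $z_1,\dots,z_k\in\Lambda_n$. The probability that every $A_{z_i}(s,\eps n)$ has $j$ arms is at most $C(k,\eps)\prod_i\pi_j(s,d_i)$, where $d_1=n$ and $d_i$ is the distance from $z_i$ to the preceding points. If $Y$ counts the points $z\in s\Z^2\cap\Lambda_n$ with this property, summation and \eqref{eq:arms} give
\begin{equation}\label{eq:moments}
\E Y^k\leq C(k,\eps)\big((n/s)^2\pi_j(s,n)\big)^k .
\end{equation}

\paragraph{Faces and gluing.}
We use the separation of arms \cite{K87,N08} in the language of faces from \cite{GPS13}. The \textit{outward exploration} of $A_z(n,2n)$ follows all interfaces issued from the inner boundary until they leave the annulus. If some of them cross it, the explored region is bounded by monochromatic paths of alternating colours, the \textit{faces}, which join the endpoints of consecutive crossing interfaces. We also reveal all sites behind the faces. The sites in front of them remain independent. Four alternating arms that come from behind and cross the annulus lead, through revealed sites, to four faces of alternating colours. The \textit{inward exploration} is defined symmetrically.

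An exploration is \textit{$\eta$-separated} if the endpoints of its crossing interfaces are at mutual distance at least $\eta n$. The two standard facts are the following.
\begin{itemize}
\item \textit{Separation.} The probability that an exploration is not $\eta$-separated is at most $\delta(\eta)$, where $\delta(\eta)\to0$ as $\eta\to0$, uniformly in $n$.
\item \textit{Gluing.} Suppose that finitely many $\eta$-separated explorations face a common unrevealed region, and that the radii and mutual distances of their annuli are comparable. Prescribe connections between faces of equal colour, along a planar diagram in which opposite colours do not meet. The conditional probability that the diagram is realised by monochromatic paths is bounded below in terms of $\eta$, the diagram and the comparability constants only.
\end{itemize}
The second fact is RSW and FKG, applied in disjoint corridors and in small annuli around one endpoint of each face. We use it together with the next lemma.

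\begin{lem}\label{lem:extend}
Let $E$ be determined by the sites of $\Lambda_{8s}$ and by independent randomness, with $\P(E\cap\Arm(s,16s))\geq\kappa$. There are $c,\eta>0$ depending only on $\kappa$ with the following property. For $N\geq16s$, with probability at least $c\pi_4(s,N)$, the event $E\cap\Arm(s,2N)$ occurs and the outward exploration of $A(N,2N)$ is $\eta$-separated.
\end{lem}

\begin{proof}
Take $\eta'$ small and $N'=8N$. With probability at least $\kappa/2$, the event $E\cap\Arm(s,16s)$ occurs and the outward exploration of $A(8s,16s)$ is $\eta'$-separated. Independently, with probability at least
\[
\pi_4(32s,N')-\delta(\eta')\pi_4(64s,N')\geq c\pi_4(s,N),
\]
the event $\Arm(32s,N')$ occurs and the inward exploration of $A(32s,64s)$ is $\eta'$-separated. Gluing gives $\P(E\cap\Arm(s,2N))\geq c(\kappa)\pi_4(s,N)$. The separation requirement in $A(N,2N)$ removes at most $\delta(\eta)\pi_4(s,N)$.
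\end{proof}

\paragraph{Near-critical perturbations.}
Mark each site independently with probability $u/(n^2\pi_4(n))$, and let $\omega^-$ be obtained from the critical configuration $\omega$ by closing the marked sites. Kesten's scaling relation for the correlation length, with the exponential decay beyond that length \cite{K87,N08}, gives
\begin{equation}\label{eq:subcrit}
\lim_{u\to\infty}\limsup_{n\to\infty}\P\big(A(3n,4n)\text{ has an open crossing in }\omega^-\big)=0.
\end{equation}
By \cite[Lemma 8.4]{GPS18}, for fixed $u$ and all $l\leq m\leq n$,
\begin{equation}\label{eq:stable}
\P\big(\Arm(l,m)\text{ holds in some }\omega'\text{ with }\omega^-\leq\omega'\leq\omega\big)\leq C(u)\pi_4(l,m).
\end{equation}

\paragraph{The scaling limit.}
Let $P_n=\{0,\dots,n-1\}^2$, and let $X_n^{(1)},X_n^{(2)},\dots$ be its open and closed clusters, in decreasing order of Euclidean diameter. Theorem 1.1 and Corollary 1.2 of \cite{DMMY} provide a sequence
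\[
q(n)=n^{\beta+o(1)}
\]
with the following property. Endow $X_n^{(k)}$ with its graph distance divided by $q(n)$, its counting measure divided by $n^2\pi_1(n)$, and the embedding $x\mapsto x/n$. Then for every $k$,
\begin{equation}\label{eq:GHP}
X_n^{(k)}\longrightarrow(X^{(k)},d,\mu,\iota)\qquad\text{in law,}
\end{equation}
in the Gromov--Hausdorff--Prokhorov sense, jointly with uniform convergence of the embeddings. The limit is a $\mathrm{CLE}_6$ gasket: a compact metric space with a finite non-zero measure $\mu$ and a continuous map $\iota$ to the plane. (The convention for the one-arm probability affects $\mu$ only by a constant factor.) We have $\beta\leq4/3$, see \cite{DHS}, and we may assume $q\geq1$. The Euclidean scale of a ball of radius $t$ is
\[
R_t:=\min\{n:q(n)\geq t\}.
\]

\begin{lem}\label{lem:apriori}
\begin{enumerate}
\item[(i)] For $\eps,\delta>0$ there is $K$ such that, for every $n$, the following holds with probability at least $1-\delta$. Every open cluster of $P_n$ of Euclidean diameter at least $\eps n$ has $D_{P_n}$-diameter at most $Kq(n)$, and every open path in $P_n$ with endpoints at least $\eps n$ apart has length at least $q(n)/K$.
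\item[(ii)] For $m\leq n$, the probability that $A(n,2n)$ has an open crossing of length at most $c(n/m)q(m)$ is at most $Ce^{-cn/m}$.
\item[(iii)] We have $q(n)\leq Cq(m)$ for $m\leq n\leq2m$, and $q(n)\geq c(n/m)q(m)$ for $m\leq n$.
\end{enumerate}
\end{lem}

\begin{proof}
The number of clusters of diameter at least $\eps n$ is tight, by RSW and BK. So (i) follows from \eqref{eq:GHP}, the compactness of the limits and the continuity of $\iota$.

For (ii) we may take $m$ large. Tile the plane by cells of side $m/10$. Call a cell fast if an open path of length less than $q(m)/K$ leads from it to distance $m/4$. These events have finite range, and their probability is as small as we wish when $K$ is large. A crossing meets a connected set of $k\asymp n/m$ cells, a fixed proportion of which have disjoint $m/4$-neighbourhoods. There are at most $C^k$ such sets. Outside an event of probability $Ce^{-ck}$, in each of them at least half of the selected cells are not fast. This gives (ii).

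The box $P_m\subset P_n$ has an open left-right crossing with probability $1/2$. If $n\leq 2m$, (i) shows that with positive probability the shortest one has length between $q(n)/K$ and $Kq(m)$. This is the first part of (iii). A left-right crossing of $P_n$ crosses one of a bounded number of translates of $A(n/10,n/5)$. Comparing (i) and (ii) gives the second part when $n/m$ is large, and the first part extends it to all $m\leq n$.
\end{proof}

The next lemma is what \eqref{eq:GHP} says about balls in the whole plane. Its proof, given in the Appendix, uses only the facts above.

\begin{lem}\label{lem:balls}
The sequence $q$ is regularly varying with index $\beta$. Let $f\geq0$ be bounded and Lipschitz on $\R^2$, let $u>0$, and let $t_n\sim uq(n)$. Then
\[
\chi(n)^{-1}\sum_xf(x/n)\,\P(D(0,x)\leq t_n)
\]
has a limit depending only on $f$ and $u$. For $f=1$ the limit is $v_*u^\alpha$, where $\alpha:=43/(24\beta)$ and $0<v_*<\infty$.
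\end{lem}

In particular $q(R_t)\sim t$. Since $\beta<3/2$, Potter's bounds \cite{BGT} and Lemma \ref{lem:apriori} give
\begin{equation}\label{eq:potter}
c\,(n/m)\leq q(n)/q(m)\leq C\,(n/m)^{3/2},\qquad m\leq n.
\end{equation}

\underline{\textit{Notation}}: The constants $c,C\in(0,\infty)$ may change from line to line. They never depend on scales, sites or frequencies.

\section{Regularity of the chemical distance}\label{sec:reg}

\subsection{Main result}

The following theorem says that the law of $D(0,x)$ is spread evenly over the integers at its natural scale.

\begin{thm}\label{thm:reg}
For $r\geq1$, $x\notin\Lambda_r$, $t\in\Z$ and every configuration $\zeta$ of the sites outside $\Lambda_r$,
\begin{align*}
\P(D(0,x)=t\mid\zeta)&\leq C\pi_1(r)/q(r),\\
\big|\P(D(0,x)=t+1\mid\zeta)-\P(D(0,x)=t\mid\zeta)\big|&\leq C\pi_1(r)/q(r)^2 .
\end{align*}
\end{thm}

As $\zeta$ is arbitrary, the same holds for $D_\Omega$ whenever $\Omega\supset\Lambda_r$. If $r=|x|/3$, the left-hand sides vanish unless $x\lr\partial\Lambda_r(x)$ in $\zeta$. Therefore, for $x\neq0$,
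\begin{equation}\label{eq:twopoint}
\begin{split}
\P(D(0,x)=t)&\leq C\pi_1(|x|)^2/q(|x|),\\
|\P(D(0,x)=t+1)-\P(D(0,x)=t)|&\leq C\pi_1(|x|)^2/q(|x|)^2 .
\end{split}
\end{equation}

\subsection{Toolbox}

\paragraph{Beads.}
A configuration $\xi$ on $A(s,16s)$ is a \textit{collar} at scale $s$ if it satisfies $\Arm(s,16s)$ and if $A(s,8s)$ contains a circuit $\Gamma$ around $\Lambda_s$ with exactly two open sites $a,b$. We choose $\Gamma$ by a fixed rule depending only on $A(s,8s)$. The \textit{bead} consists of $\Gamma$ and its interior, its \textit{core} is $\Lambda_s$, and its \textit{length} $L\leq\infty$ is the chemical distance from $a$ to $b$ within the bead.

The two open arms of a collar pass through $a$ and $b$ respectively. They are separated by the closed arms, so an open path from $a$ to $b$ in $\Lambda_{16s}$ must visit the core. If it is self-avoiding, it then stays in the bead. Thus $L=D_{\Lambda_{16s}}(a,b)$, and Lemma \ref{lem:apriori} gives
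\begin{equation}\label{eq:tightL}
\lim_{K\to\infty}\sup_s\P\big(\xi\text{ is a collar},\ Kq(s)<L<\infty\big)=0.
\end{equation}

The simplest example is the \textit{straight box}: $s=2$, and the open sites of $\Lambda_{16}$ are exactly those of the horizontal axis. Closing $(0,0)$ and opening $(-1,1)$ and $(0,1)$ increases its length by exactly $1$.

\paragraph{Active boxes.}
A class $\mathcal M$ of probability laws on $\Z$ is \textit{$\kappa$-available at scale $s$} if, with probability at least $\kappa$, the configuration $\xi$ is a collar for which some $\nu_\xi\in\mathcal M$ satisfies
\begin{equation}\label{eq:available}
\P(L=t\mid\xi)\geq\kappa\,\nu_\xi(t)\qquad\text{for all }t\in\Z.
\end{equation}
The left-hand side depends only on the restriction of $\xi$ to $A(s,8s)$, and we choose $\nu_\xi$ as a function of that restriction.

We isolate this component of the law by the usual splitting device. If $\xi$ is such a collar and $L=t<\infty$, we declare the box $\Lambda_{16s}$ \textit{active} with probability $\kappa\nu_\xi(t)/\P(L=t\mid\xi)$, using an independent uniform variable. In all other cases it is inactive. The box is active with probability at least $\kappa^2$, and this event has the form $E\cap\Arm(s,16s)$ required in Lemma \ref{lem:extend}. Given $\xi$ and activity, $L$ has law $\nu_\xi$.

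We do the same in the disjoint boxes $\Lambda_{16s}(z)$, $z\in40s\Z^2$, and add the index $z$ to the notation. Fix a finite family of these boxes. Let $\F$ be generated by the set of its active boxes and by all sites outside their cores. Define the \textit{reduced graph} from the graph of open sites by deleting the interior of $\Gamma_z$ and adding an edge $a_zb_z$ of length $L_z$, for each active box of the family. Three properties follow from the definitions.
\begin{itemize}
\item Chemical distances between sites outside the boxes are distances in the reduced graph.
\item Apart from the lengths $L_z$, the reduced graph is $\F$-measurable.
\item Given $\F$, the lengths $L_z$ of the active boxes are independent, with laws in $\mathcal M$.
\end{itemize}

An annulus is \textit{pinched} if it contains two active boxes such that each of its open crossings visits one of their two cores. Let $N_e(m,n)$ be the number of pinched annuli $A_e(8^j,8^{j+1})$ contained in $A_e(m,n)$. The next lemma shows that a site with four arms is surrounded by many of them.

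\begin{lem}\label{lem:pinch}
Fix a class that is $\kappa$-available at scale $s$, and $\lambda\in(0,1)$. There are $c,C,\gamma>0$, depending only on $\kappa$ and $\lambda$, such that:
\begin{enumerate}
\item[(i)] $\P\big(\Arm(n/2,16n),\ A(n,8n)\text{ is pinched}\big)\geq c$ for $n\geq Cs$;
\item[(ii)] for every site $e$ and $0\leq m\leq n$,
\[
\E\Big[\one_{\Arm_e(m,n)}\lambda^{N_e(m,n)}\Big]\leq C\pi_4(m,n)\Big(\frac{m\vee s}{n\vee s}\Big)^\gamma .
\]
\end{enumerate}
\end{lem}

\begin{proof}
The position of the centre relative to the grid plays no role, and we omit it.

\textit{One annulus.} Let $l\leq n$, $8n\leq l'$ and $n\geq Cs$. Write $\Arm=\Arm(l,l')$, and let $T$ be the event that $A(n,8n)$ is pinched. Explore $A(n,2n)$ outwards and $A(4n,8n)$ inwards, and let $\mathrm{Sep}$ be the event that both explorations are $\eta$-separated. Let $\G$ be generated by the explorations, the sites outside $A(n,8n)$, and the uniform variables of the boxes not contained in $A(n,8n)$. Let $H\in\G$ be the event that $\mathrm{Sep}$ holds and that four alternating inner faces $F_1',\dots,F_4'$ and four alternating outer faces $F_1,\dots,F_4$ are joined by revealed arms to the respective boundaries of $A(l,l')$. Odd indices denote open faces. Then $\Arm\cap\mathrm{Sep}\subset H$. We claim that
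\begin{equation}\label{eq:onepinch}
\P(\Arm\cap T\mid\G)\geq c(\eta,\kappa)\qquad\text{on }H.
\end{equation}

Take two squares of side $n/10$ centred at $(\pm3n,0)$. Let $Z$ count the pairs of grid points $(z,z')$, one in each square, such that $\Arm$ holds, their boxes pinch $A(n,8n)$, and $\Arm_z(s,n/10)\cap\Arm_{z'}(s,n/10)$ holds. For a given pair, apply Lemma \ref{lem:extend} at $z$ and $z'$ to the event of being active, with $N=n/10$. Then glue as follows. Join $F_2'$ to $F_2$ and $F_4'$ to $F_4$. Join the two open arms of $z$ to $F_1'$ and $F_1$, and those of $z'$ to $F_3'$ and $F_3$. Join the two closed arms of each box to $F_2$ and $F_4$. Active beads have finite length, so $\Arm$ holds. The closed paths and the two cores form a circuit in $A(n,8n)$, so the pair is counted by $Z$. Hence, on $H$,
\[
\E[Z\mid\G]\geq c\big((n/s)^2\pi_4(s,n)\big)^2 .
\]
Also $Z\leq Y^2$, where $Y$ counts the grid points $z$ of the two squares that satisfy $\Arm_z(s,n/10)$. The variable $Y$ is independent of $\G$. Now \eqref{eq:moments} with $k=4$ and the Cauchy--Schwarz inequality give \eqref{eq:onepinch}. Taking $l=n/2$, $l'=16n$ and $\eta$ small proves (i).

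\textit{A block of annuli.} Consider a block of $J$ consecutive annuli $A(8^j,8^{j+1})$ with $8^j\geq Cs$. Let $\Arm$ be the four-arm event across the block, define $T_j,\mathrm{Sep}_j,\G_j$ as above, and let $N=\sum_j\one_{T_j}$. Since $N-\one_{T_j}$ is $\G_j$-measurable, \eqref{eq:onepinch} gives
\[
\E\big[\one_{\Arm\cap\mathrm{Sep}_j}\lambda^N\big]\leq C(\eta,\kappa)\,\E\big[\one_{\Arm\cap T_j}\lambda^{N-1}\big].
\]
By independence and quasi-multiplicativity, $\P(\Arm\setminus\mathrm{Sep}_j)\leq C\delta(\eta)\P(\Arm)$ with $C$ absolute. We average over $j$ and use that $N\lambda^{N-1}$ is bounded:
\[
\E\big[\one_\Arm\lambda^N\big]\leq\Big(C\delta(\eta)+\frac{C(\eta,\kappa,\lambda)}{J}\Big)\P(\Arm).
\]
Choose $\eta$ and then $J$ so that the bracket is at most $1/(2C_0)$, where $C_0$ is the quasi-multiplicativity constant. The annulus $A(m,n)$ contains $k$ consecutive blocks, where $k\geq c\log\frac{n\vee s}{m\vee s}-C$. They are independent, so the left-hand side of (ii) is at most $C2^{-k}\pi_4(m,n)$.
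\end{proof}

We can now build large beads with prescribed contents. Let $\G_r$ be generated by the sites outside $\Lambda_r$ and the inward exploration of $A(r/2,r)$.

\begin{lem}\label{lem:thread}
For large $r$ there is an event $H_r\in\G_r$, with $\P(H_r)\geq c$, on which there is a collar at scale $r$ and the following holds. Let $k\geq0$ and $\eps\leq1/2$. Let $z_1,\dots,z_k\in\Lambda_{r/4}$ be at mutual distance at least $\eps r$, and let $s\leq\eps r/200$. Let $E$ be as in Lemma \ref{lem:extend}, and suppose that $E\cap\Arm(s,16s)$ implies a collar at scale $s$ whose bead has finite length.

Then, given $\G_r$, with probability at least $c(k,\eps,\kappa)\pi_4(s,r)^k$, the translate of $E$ occurs at each $z_i$, the bead at scale $r$ has finite length, and each open path from $a$ to $b$ in it visits all the cores $\Lambda_s(z_i)$.
\end{lem}

\begin{proof}
The straight box shows that the class of all laws is available at scale $2$. Apply Lemma \ref{lem:pinch}(i) to it. If the boxes at $z,z'$ pinch $A(r,8r)$, closing $a_z$ and $a_{z'}$ destroys all its open crossings. By duality it contains a circuit with at most two open sites, and on $\Arm(r/2,16r)$ with exactly two. Let $H_r$ be the event that there is a collar, that $\Arm(r/2,16r)$ holds, and that the exploration is $\eta$-separated. Then $\P(H_r)\geq c$ for a small absolute $\eta$.

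On $H_r$, four alternating faces $F_1,\dots,F_4$ are joined to $\partial\Lambda_{16r}$, the open ones $F_1,F_3$ through $a$ and $b$. Apply Lemma \ref{lem:extend} at each $z_i$ with $N=\eps r/10$. Glue the open arms of the small beads in series from $F_1$ to $F_3$. Join the two closed arms of each small bead to $F_2$ and $F_4$. Then $a$ and $b$ are connected, and each core together with its two closed arms separates them in $\Lambda_{16r}$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:reg}}

We first find, for each frequency, beads that damp it. We then put many of them in series to obtain a bead with a smooth length. Finally we show that all crossings use smooth beads. Write $\hat\nu(\theta)=\sum_te^{i\theta t}\nu(t)$.

\subsubsection{One frequency}

\begin{lem}\label{lem:freq}
There are $\kappa>0$ and $\lambda\in(0,1)$ such that, whenever $0<|\theta|\leq\pi$, the class $\{\nu:|\hat\nu(\theta)|\leq\lambda\}$ is $\kappa$-available at some scale $s$ with $q(s)\leq C/|\theta|$.
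\end{lem}

\begin{proof}
If $|\theta|$ is bounded away from $0$, use the straight box and the uniform law on two consecutive integers, for which $|\hat\nu(\theta)|=\cos(\theta/2)$.

For small $\theta$, we show that the length of a bead at a large scale $r$ fluctuates at the order $q(r)$. Lemma \ref{lem:thread} with $k=0$ gives $\P(L<\infty\mid\G_r)\geq c_1$ on $H_r$. By \eqref{eq:tightL} and Markov's inequality there is $K_1$ such that
\begin{equation}\label{eq:short}
\P(L\leq K_1q(r)\mid\G_r)\geq c_1/2
\end{equation}
on $H_r$, except on a subset of probability at most $\P(H_r)/4$.

In particular, at every large scale $s$ a collar with a bead of finite length has probability bounded below. By Lemma \ref{lem:apriori}, this remains so if we also require every open crossing of $A(s,8s)$ to have length at least $c_0q(s)$, for a small absolute $c_0$. Apply Lemma \ref{lem:thread} to this event, with $k=M^2$, $\eps=1/(4M)$ and $s=\lfloor r/(800M)\rfloor$. On $H_r$, with conditional probability at least $c_2(M)$, we obtain
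\[
\infty>L\geq c_0M^2q(s)\geq cM^{1/2}q(r),
\]
by \eqref{eq:potter}. Fix $M$ with $cM^{1/2}\geq2K_1$. As before, there is $K_2$ such that
\begin{equation}\label{eq:long}
\P\big(2K_1q(r)\leq L\leq K_2q(r)\mid\G_r\big)\geq c_2/2
\end{equation}
on $H_r$, except on a subset of probability at most $\P(H_r)/4$.

Thus \eqref{eq:short} and \eqref{eq:long} both hold on an event $H'\subset H_r$ of probability at least $\P(H_r)/2$. With probability at least $\P(H_r)/4$, the configuration $\xi$ satisfies $\P(H'\mid\xi)\geq\P(H_r)/4$. Such a $\xi$ is a collar, and both ranges of $L$ have conditional probability bounded below given $\xi$. Let $\nu_\xi$ be the equal mixture of the laws of $L$ given $\xi$ and given each of the two ranges. It satisfies \eqref{eq:available} with an absolute $\kappa$.

Take for $r$ the largest integer with $K_2q(r)|\theta|\leq1$. It is large when $\theta$ is small, and $q(r)|\theta|\geq c$. If $L',L''$ are independent with law $\nu_\xi$, then $cK_1\leq|\theta(L'-L'')|\leq1$ with probability at least $1/2$. Hence $|\hat\nu_\xi(\theta)|^2=\E\cos(\theta(L'-L''))$ is bounded away from $1$.
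\end{proof}

\subsubsection{All frequencies}

A \textit{tent of width $w$} is a translate of the law on $\{1,\dots,w\}$ proportional to $\min(t,w+1-t)$. It satisfies $\nu(t)\leq4/w$ and $|\nu(t+1)-\nu(t)|\leq4/w^2$ for all $t\in\Z$.

\begin{lem}\label{lem:tent}
There are $\kappa,c>0$ such that, at every large scale $r$, the tents of width $\lceil cq(r)\rceil$ are $\kappa$-available.
\end{lem}

\begin{proof}
Let $\gamma$ be given by Lemma \ref{lem:pinch} for the constants of Lemma \ref{lem:freq}. Fix an integer $k\geq5/\gamma$ and put $\rho=r/(1000k)$. Choose boxes $Q_1,\dots,Q_k$ of radius $\rho$, with centres in $\Lambda_{r/8}$ at mutual distance at least $30\rho$. Fix a collar $\xi$ at scale $r$. Call a site \textit{pivotal} if $L<\infty$ and the site lies on every open path from $a$ to $b$ in the bead. By duality, a pivotal site has four alternating arms to $\Gamma$. Set
\[
W=\prod_{i=1}^k\frac{\#\{\text{pivotal sites in }Q_i\}}{r^2\pi_4(r)},\qquad
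f_p(t)=\E\big[W^p\one_{\{L=t\}}\mid\xi\big],\quad p=1,2 .
\]
We claim that, for every collar $\xi$ and $|\theta|\leq\pi$,
\begin{equation}\label{eq:fourier}
|\hat f_p(\theta)|\leq C\big(1+|\theta|q(r)\big)^{-3}.
\end{equation}

By continuity we may assume $\theta\neq0$. We use the class and the scale $s$ of Lemma \ref{lem:freq}. Consider $p=2$, and expand $W^2$ as a sum over tagged sites $e_i,e_i'\in Q_i$, $i\leq k$. For fixed tagged sites, form the reduced graph with the grid boxes that lie in $\Lambda_r$ and contain no tagged site. The event $\mathrm{Piv}$ that all tagged sites are pivotal is then $\F$-measurable. With $d_i=|e_i-e_i'|$, the $3k$ annuli
\[
A_{e_i}(0,d_i/3),\qquad A_{e_i'}(0,d_i/3),\qquad A_{e_i}(2d_i,8\rho)
\]
are disjoint, lie in $\Lambda_r$ and contain no tagged site. On $\mathrm{Piv}$, each has four arms.

Suppose that $\mathrm{Piv}$ holds, and that a pinched annulus around $e_i$ lies in the first or the third of these. A self-avoiding open path from $a$ to $b$ in the bead goes through $e_i$, so it contains two disjoint crossings of the pinched annulus. A crossing that visits the core at $z$ contains $a_z$. The two crossings therefore visit different cores, and both small beads are traversed by every such path. Consequently $L$ is the sum of the lengths of these unavoidable beads and of a function of $\F$ and the other lengths. Conditional independence gives, on $\mathrm{Piv}$,
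\[
\big|\E[e^{i\theta L}\mid\F]\big|\leq\prod_{i=1}^k\lambda^{N_{e_i}(0,d_i/3)+N_{e_i}(2d_i,8\rho)} .
\]
We bound $\one_{\mathrm{Piv}}$ by the product of the $3k$ four-arm indicators. Independence, Lemma \ref{lem:pinch}(ii) and quasi-multiplicativity yield
\[
\big|\E[\one_{\mathrm{Piv}}e^{i\theta L}\mid\xi]\big|\leq C\prod_{i=1}^k\pi_4(d_i)\pi_4(r)\Big(\frac{s}{r\vee s}\Big)^\gamma .
\]
By \eqref{eq:arms}, $\sum_{|y|\leq r}\pi_4(|y|)\leq Cr^2\pi_4(r)$. Summing over the tagged sites gives $|\hat f_2(\theta)|\leq C(s/(r\vee s))^{\gamma k}$. The same bound for $\hat f_1$ follows from the terms with $e_i=e_i'$. Finally, \eqref{eq:potter} and $q(s)\leq C/|\theta|$ give $s/(r\vee s)\leq C(1+|\theta|q(r))^{-2/3}$. This proves \eqref{eq:fourier}.

By Fourier inversion, for every collar and all $t$,
\begin{equation}\label{eq:inversion}
\E[W^2\mid\xi]\leq C,\qquad f_2(t)\leq\frac C{q(r)},\qquad|f_1(t+1)-f_1(t)|\leq\frac C{q(r)^2}.
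\end{equation}
For a lower bound, apply Lemma \ref{lem:thread} to straight boxes centred at any $e_1\in Q_1,\dots,e_k\in Q_k$. With probability at least $c\pi_4(r)^k$, there is a collar and all these sites are pivotal. So $\E[W;\text{collar}]\geq c$. By \eqref{eq:tightL}, \eqref{eq:inversion} and the Cauchy--Schwarz inequality, $\E[W;\text{collar},L\leq Kq(r)]\geq c/2$ for some fixed $K$.

Since $\E[W\mid\xi]\leq C$, with probability bounded below $\xi$ is a collar with $\sum_{t\leq Kq(r)}f_1(t)\geq c$. For such a collar $f_1\geq c/q(r)$ at some point. By \eqref{eq:inversion}, the same holds, with a smaller constant, on an interval of $\lceil cq(r)\rceil$ integers. It remains to remove the weight $W$. On that interval, the Cauchy--Schwarz inequality gives
\[
\P(L=t\mid\xi)\geq\frac{f_1(t)^2}{f_2(t)}\geq\frac c{q(r)} .\qedhere
\]
\end{proof}

\subsubsection{All crossings}

From now on, active boxes refer to the tents of Lemma \ref{lem:tent}. An annulus is \textit{blocked} at scale $s$ if each of its open crossings visits the core of an active box of scale $s$ contained in it.

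\begin{lem}\label{lem:block}
For every $\delta>0$ there is $\eps>0$ such that, for all large $n$, the annulus $A(n,8n)$ is blocked at scale $\lfloor\eps n\rfloor$ with probability at least $1-\delta$.
\end{lem}

\begin{proof}
Mark sites with probability $p=u/(n^2\pi_4(n))$, independently of everything else. By \eqref{eq:subcrit}, we can fix $u$ so that, with probability at least $1-\delta/3$, closing the marked sites of $A(3n,4n)$ destroys all open crossings of $A(n,8n)$. On this event, let $M$ be a subset of these marked sites which has the same effect and is minimal for inclusion. Every open crossing meets $M$. By minimality, each $e\in M$ satisfies $\Arm_e(0,n)$ in the configuration where $M\setminus\{e\}$ has been closed.

Suppose that two sites $e,e'\in M$ are at distance $d$, with $0<d\leq\eta n$. Then both are marked, and the event in \eqref{eq:stable} holds in each of $A_e(0,d/3)$, $A_{e'}(0,d/3)$ and $A_e(2d,n)$. These five conditions are independent. So such a pair exists with probability at most
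\[
C(u)\,n^2p^2\,\pi_4(n)\sum_{|y|\leq\eta n}\pi_4(|y|)\leq C(u)\,\frac{\eta^2\pi_4(\eta n)}{\pi_4(n)}\leq C(u)\,\eta^{1/2}.
\]
Fix $\eta$ so that this is at most $\delta/3$. When there is no such pair, each $e\in M$ satisfies $\Arm_e(0,\eta n)$ in the original configuration.

By Lemma \ref{lem:pinch}(ii), the mean number of marked sites $e\in A(3n,4n)$ that satisfy $\Arm_e(0,\eta n)$ and $N_e(0,\eta n)=0$ is at most
\[
Cn^2p\,\pi_4(\eta n)(\eps/\eta)^\gamma\leq C(u,\eta)\,\eps^\gamma .
\]
This is at most $\delta/3$ for small $\eps$. Outside the three exceptional events, every $e\in M$ is surrounded by a pinched annulus inside $A(n,8n)$. An open crossing of $A(n,8n)$ contains some $e\in M$. It therefore crosses that pinched annulus and visits an active core.
\end{proof}

Fix $\eps$ corresponding to $\delta=8^{-6}$, and write $q_j=q(8^j)$. For each site $z$ and each $j\geq j_0$, with $j_0$ a large constant, equip the annulus $A_z^j=A_z(8^j,8^{j+1})$ with its own grid of scale $\lfloor\eps8^j\rfloor$ centred at $z$, and with its own independent uniform variables. Let $\F_z^j$ be the $\sigma$-field $\F$ for the boxes contained in $A_z^j$, enlarged by the uniform variables of all other annuli.

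Let $y\notin\Lambda_{8^{j+1}}(z)$. The event that $A_z^j$ is blocked and $z\lr y$ belongs to $\F_z^j$. On this event, every path from $z$ to $y$ in the reduced graph uses at least one of the added edges, whose number is bounded. Sorting self-avoiding paths by the set $I$ of added edges that they use, we get
\[
D(z,y)=\min_{I\in\mathcal I}\Big(c_I+\sum_{i\in I}L_i\Big).
\]
The family $\mathcal I$ of non-empty sets and the integers $c_I$ are $\F_z^j$-measurable. By Lemma \ref{lem:min} in the Appendix, the conditional law $\nu$ of $D(z,y)$ given $\F_z^j$ satisfies, on this event,
\begin{equation}\label{eq:key}
\nu(t)\leq\frac C{q_j},\qquad|\nu(t+1)-\nu(t)|\leq\frac C{q_j^2},\qquad\operatorname{diam}(\operatorname{supp}\nu)\leq Cq_j .
\end{equation}
The same is true for $D_\Omega$ if $\Omega\supset\Lambda_{8^{j+1}}(z)$.

\begin{proof}[Proof of Theorem \ref{thm:reg}]
We may take $r$ large. Let $j_1$ be the largest $j$ with $8^{j+1}\leq r$, and let $J$ be the largest $j\in[j_0,j_1]$ such that $A_0^j$ is blocked. The annuli are independent of each other and of $\zeta$. So $J$ fails to exist with probability at most $Cr^{-6}\leq C\pi_1(r)/q(r)^2$. The event $\{J=j,\ 0\lr x\}$ belongs to $\F_0^j$, and its conditional probability given $\zeta$ is at most $8^{-6(j_1-j)}\pi_1(8^j)$. By \eqref{eq:key}, the two quantities in the theorem are bounded, for $p=1$ and $p=2$ respectively, by
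\[
Cr^{-6}+C\sum_{j=j_0}^{j_1}8^{-6(j_1-j)}\frac{\pi_1(8^j)}{q_j^p}\leq C\frac{\pi_1(r)}{q(r)^p},
\]
where we used \eqref{eq:arms} and \eqref{eq:potter}.
\end{proof}

\section{Approximation of the spheres}\label{sec:approx}

We now compare spheres of nearby radii in the same configuration. We shall see in the next section that the normalisation $\chi(R_t)/t$ below is the order of $\E|S_t|$.

\begin{thm}\label{thm:spheres}
There are $c,C>0$ such that, for all integers $1\leq t\leq t'\leq2t$ and every $U\subset\Z^2$,
\[
\E\Big|\,|S_{t'}\cap U|-|S_t\cap U|\,\Big|\leq C\Big(\frac{t'-t}t\Big)^c\,\frac{\chi(R_t)}t .
\]
\end{thm}

The main step is the following estimate at a single spatial scale.

\begin{lem}\label{lem:L2}
Let $o$ be a site with $\Lambda_r(o)\subset\Omega$. Let $U$ be a set of at most $r^2$ sites such that $\Lambda_r(x)\subset\Omega\setminus\Lambda_r(o)$ for all $x\in U$. Put $Z(t)=\#\{x\in U:D_\Omega(o,x)=t\}$. Then for all $t,t'\in\Z$,
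\[
\E|Z(t)-Z(t')|\leq C\Big(\frac{|t-t'|}{q(r)}\Big)^c\,\frac{\chi(r)}{q(r)} .
\]
\end{lem}

\begin{proof}
Let $Z_h(t)=h^{-1}\sum_{l=0}^{h-1}Z(t+l)$. It suffices to prove that, for $|t-t'|\leq h$ and $\eps:=h/q(r)$,
\begin{equation}\label{eq:block}
\E|Z_h(t)-Z_h(t')|\leq C\eps^c\chi(r)/q(r).
\end{equation}
Indeed $Z=Z_1$ and $Z_{2h}(t)-Z_h(t)=\frac12(Z_h(t+h)-Z_h(t))$. We can therefore telescope, at $t$ and at $t'$, along powers of $2$ up to the first one that exceeds $|t-t'|$.

Write $D_x=D_\Omega(o,x)$. Then $Z_h(t)-Z_h(t')=\sum_{x\in U}g(D_x)$, with $g=h^{-1}(\one_{[t,t+h)}-\one_{[t',t'+h)})$. Let $G\geq0$ be a function on $\Z$, and let $E$ be an event that does not involve the sites of $\Lambda_r(o)$. Theorem \ref{thm:reg} gives
\begin{equation}\label{eq:star}
\E[G(D_x)\one_E]\leq C\|G\|_1\frac{\pi_1(r)}{q(r)}\,\P\big(E,\ x\lr\partial\Lambda_r(x)\big).
\end{equation}
As $\|g\|_1\leq2$, this proves \eqref{eq:block} unless $\eps$ is small, which we now assume.

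Let $\sigma_1$ be the least integer with $q(\sigma_1)\geq h\eps^{-0.01}$. Set $\sigma_2=\sigma_1\eps^{-0.01}$ and $\sigma_3=\sigma_2\eps^{-0.01}$. The scale $\sigma_1$ is large, and $q(\sigma_1)\leq C\eps^{0.99}q(r)$. So \eqref{eq:potter} gives
\begin{equation}\label{eq:sigma}
\sigma_3\leq C\eps^{0.64}r .
\end{equation}

\textit{Truncation.} Let $C_x$ be the event that $A_x(\sigma_2,\sigma_3)$ does not have two disjoint open crossings. Let $E_x^j\in\F_x^j$ be the event that $C_x$ holds and that $j$ is the least index for which $A_x^j$ lies in $A_x(\sigma_1,\sigma_2)$ and is blocked. Put $E_x=\bigcup_jE_x^j$. By independence, BK and \eqref{eq:arms},
\begin{align*}
\P\big(E_x^c,\ x\lr\partial\Lambda_r(x)\big)
&\leq C\pi_1(\sigma_1)(\sigma_1/\sigma_2)^6\pi_1(\sigma_2,r)+\pi_1(\sigma_2)\pi_1(\sigma_2,\sigma_3)^2\pi_1(\sigma_3,r)\\
&\leq C\eps^c\pi_1(r).
\end{align*}
By \eqref{eq:star}, the terms $g(D_x)\one_{E_x^c}$ contribute at most the right-hand side of \eqref{eq:block}. We split the other terms as
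\[
g(D_x)\one_{E_x}=M_x+\Delta_x,\qquad M_x=\sum_j\one_{E_x^j}\,\E[g(D_x)\mid\F_x^j].
\]

\textit{Conditional means.} On $E_x^j$, \eqref{eq:key} shows that $|\E[g(D_x)\mid\F_x^j]|\leq Ch/q_j^2$, and that this mean vanishes unless $|D_x-t|\leq Cq_j$. Hence $|M_x|\leq G(D_x)$, where
\[
G(l)=\sum_{j:\,8^j\geq\sigma_1}\frac{Ch}{q_j^2}\one_{\{|l-t|\leq Cq_j\}},\qquad\|G\|_1\leq\frac{Ch}{q(\sigma_1)}\leq C\eps^{0.01}.
\]
By \eqref{eq:star}, the terms $M_x$ also contribute at most the right-hand side of \eqref{eq:block}.

\textit{Two distant sites.} We claim that $\E[\Delta_x\Delta_y]=0$ when $|x-y|>2\sigma_3$. On $C_x$, a self-avoiding open path from $o$ to $y$ cannot enter $\Lambda_{\sigma_2}(x)$. Let $\Delta_y'$ be defined like $\Delta_y$, but with distances measured in $\Omega\setminus\Lambda_{\sigma_2}(x)$. Since $C_x$ belongs to each of the $\sigma$-fields $\F_y^j$ involved, $\Delta_y=\Delta_y'$ on $C_x$. The variable $\Delta_y'$ involves neither the sites of $\Lambda_{\sigma_2}(x)$ nor the uniform variables attached to $x$, so it is $\F_x^j$-measurable for each relevant $j$. On $E_x^j\subset C_x$, the variable $\Delta_x$ is centred given $\F_x^j$. This proves the claim.

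\textit{Two close sites.} For the other pairs we use
\[
|\Delta_x|\leq(|g|+G)(D_x),\qquad|\Delta_y|\leq\frac2h\one_{\{y\lr\partial\Lambda_r(y)\}} .
\]
Both $x$ and $y$ have an open arm to distance $r$ with probability at most $C\pi_1(|x-y|)\pi_1(r)$. So \eqref{eq:star} gives
\[
\E\Big(\sum_x\Delta_x\Big)^2\leq\frac{C\pi_1(r)^2}{h\,q(r)}\sum_{x\in U}\ \sum_{|y-x|\leq2\sigma_3}\pi_1(|x-y|)\leq\frac{C\chi(r)\,\sigma_3^2\pi_1(\sigma_3)}{h\,q(r)} .
\]
The sum vanishes unless $o\lr\partial\Lambda_r(o)$. By the Cauchy--Schwarz inequality,
\[
\Big(\E\Big|\sum_x\Delta_x\Big|\Big)^2\leq C\Big(\frac{\chi(r)}{q(r)}\Big)^2\,\frac{\sigma_3^2\pi_1(\sigma_3)}{\eps\,r^2\pi_1(r)} .
\]
By \eqref{eq:arms} and \eqref{eq:sigma}, the last fraction is at most $C\eps^{-1}(\sigma_3/r)^{15/8}\leq C\eps^{1/5}$. This proves \eqref{eq:block}.
\end{proof}

The last step works because the volume of a cluster grows faster than its chemical radius.

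\begin{proof}[Proof of Theorem \ref{thm:spheres}]
We may assume that $t$ is large and $t'>t$. Write $R=R_t$. For $x\neq0$ and $t\leq l\leq2t$ we have
\begin{equation}\label{eq:dominate}
\P(D(0,x)=l)\leq C\,\frac{\pi_1(R)^2}t\Big(\frac R{|x|}\Big)^{7/4}e^{-c|x|/R}.
\end{equation}
For $|x|\leq8R$ this follows from \eqref{eq:twopoint}, \eqref{eq:arms} and \eqref{eq:potter}. For $|x|>8R$, the event requires $x\lr\partial\Lambda_R(x)$ and an open crossing of $A(|x|/4,|x|/2)$ of length at most $2q(R)$. These two events are independent and do not involve $\Lambda_R$, so Theorem \ref{thm:reg} and Lemma \ref{lem:apriori}(ii) apply.

Let $\eps=(t'-t)/t$ and $\eta\in(0,1]$. By \eqref{eq:dominate}, the sites with $|x|<\eta R$ or $|x|>R/\eta$ contribute at most $C\eta^{1/4}\chi(R)/t$. Split the remaining sites of $U$ into $O(\eta^{-4})$ sets to which Lemma \ref{lem:L2} applies with $r=\lfloor\eta R/3\rfloor$. They contribute at most $C\eta^{-C}\eps^c\chi(R)/t$. We conclude by taking for $\eta$ a small power of $\eps$. Note that $r\geq1$, because $\eps\geq1/t$ and $R\geq ct^{2/3}$.
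\end{proof}

\section{The scaling law}\label{sec:law}

The following theorem is the precise form of \eqref{eq:Grassberger}. Note that $R_t$ and $\pi_1(R_t)^2$ are regularly varying in $t$, with indices $1/\beta$ and $-5/(24\beta)$.

\begin{thm}\label{thm:law}
There is a continuous function $\phi:\R^2\setminus\{0\}\to[0,\infty)$, with $0<\int\phi<\infty$, such that as $t\to\infty$ along the integers,
\[
\P(D(0,x)=t)=\frac{\pi_1(R_t)^2}t\big(\phi(x/R_t)+o(1)\big),
\]
uniformly for $x/R_t$ in any compact subset of $\R^2\setminus\{0\}$. Moreover
\[
\E|S_t|\sim\frac{\chi(R_t)}t\int\phi\sim\frac{43}{24\beta}\cdot\frac{\E|B_t|}t .
\]
In particular, $\E|S_t|$ is regularly varying with index $\frac{43}{24\beta}-1$.
\end{thm}

\subsection{Continuity in space}

Theorem \ref{thm:reg} gives regularity in $t$. We deduce regularity in $x$ from the one-arm coupling of \cite{K86,GPS13}, whose short construction we include.

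\begin{lem}\label{lem:space}
We have
\[
\lim_{\eps\to0}\ \limsup_{|x|\to\infty}\ \sup_{|x'-x|\leq\eps|x|}\ \sup_t\ \frac{q(|x|)}{\pi_1(|x|)^2}\,\big|\P(D(0,x)=t)-\P(D(0,x')=t)\big|=0 .
\]
\end{lem}

\begin{proof}
Let $m=\eps|x|$ and $\sigma=\sqrt\eps|x|$. Here $o(1)$ refers to $|x|\to\infty$ followed by $\eps\to0$.

Let $\mathrm{Bad}_z$ be the event that $z\lr\partial\Lambda_{2\sigma}(z)$ and that some $y$ connected to $z$ within $\Lambda_{2\sigma}(z)$ satisfies $D_{\Lambda_{6\sigma}(z)}(z,y)>Kq(\sigma)$. If it occurs for some $z\in\Lambda_{2\sigma}$, then $\Lambda_{4\sigma}$ has a cluster of Euclidean diameter at least $\sigma$ and of chemical diameter more than $Kq(\sigma)$. We average over $z\in\Lambda_{2\sigma}$, and use the Cauchy--Schwarz inequality, \eqref{eq:moments} and Lemma \ref{lem:apriori}(i). This gives $\P(\mathrm{Bad}_z)\leq\delta_K\pi_1(\sigma)$, with $\delta_K\to0$ as $K\to\infty$. By independence and quasi-multiplicativity,
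\begin{equation}\label{eq:bad}
\P(0\lr z,\ \mathrm{Bad}_z)\leq C\delta_K\pi_1(|x|)^2,\qquad z\in\{x,x'\}.
\end{equation}

Let $E$ and $E'$ be the events that $x$ and $x'$, respectively, are connected to $\partial\Lambda_\sigma(x)$. Both probabilities lie between $\pi_1(\sigma+m)$ and $\pi_1(\sigma-m)$, so their ratio is $1+o(1)$. We couple $\P(\cdot\mid E)$ and $\P(\cdot\mid E')$ with an unconditioned configuration $\omega$, revealing sites one at a time. We reveal $\Lambda_m(x)$ first, and go on until we have revealed the innermost $\omega$-open circuit $O$ in $A_x(m,\sigma)$ and its interior. This circuit exists with probability $1-o(1)$. By FKG, both conditioned configurations can be kept above $\omega$ at each step, so $O$ is open in both. The remaining conditioning is then $O\lr\partial\Lambda_\sigma(x)$ in both cases, and we complete the two configurations identically. Outside $\Lambda_\sigma(x)$ we always use a common independent configuration.

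A connection to $0$ requires an event outside $\Lambda_\sigma(x)$ of probability at most $C\pi_1(|x|)\pi_1(\sigma,|x|)$. After multiplication by $\P(E)$, the failure of the coupling therefore contributes $o(1)\pi_1(|x|)^2$. When the coupling succeeds, $D(0,O)$ is the same in both configurations. Outside the events in \eqref{eq:bad}, each of $D(0,x)$ and $D(0,x')$ lies between $D(0,O)$ and $D(0,O)+Kq(\sigma)$. By \eqref{eq:twopoint}, moving an endpoint of an interval by $Kq(\sigma)=o(1)q(|x|)$ changes its probability by $o(1)\pi_1(|x|)^2$. As $K$ is arbitrary, we get, uniformly over bounded intervals $I$,
\[
\big|\P(D(0,x)\in I)-\P(D(0,x')\in I)\big|=o(1)\,\pi_1(|x|)^2 .
\]

Take $I=[t,t+h)$ with $h=\lceil\delta q(|x|)\rceil$. By \eqref{eq:twopoint}, $h^{-1}\P(D(0,z)\in I)$ differs from $\P(D(0,z)=t)$ by at most $C\delta\pi_1(|x|)^2/q(|x|)$, for $z=x,x'$. Letting $\delta\to0$ ends the proof.
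\end{proof}

\subsection{Identification of the limit}

\begin{proof}[Proof of Theorem \ref{thm:law}]
Write $R=R_t$ and $\phi_t(x/R)=t\,\pi_1(R)^{-2}\P(D(0,x)=t)$. Let $f\geq0$ be bounded and Lipschitz. We apply Theorem \ref{thm:spheres} to the sets $\{x:f(x/R)>y\}$, integrate over $y$, and average over $t'\in(t,(1+\eps)t]$. As $t\to\infty$, this gives
\[
\frac1{R^2}\sum_xf\Big(\frac xR\Big)\phi_t\Big(\frac xR\Big)=\frac1{\eps\chi(R)}\sum_xf\Big(\frac xR\Big)\P\big(t<D(0,x)\leq(1+\eps)t\big)+O(\eps^c)+o(1).
\]
Since $t\sim q(R)$, the first term on the right converges by Lemma \ref{lem:balls}. As $\eps$ is arbitrary, the left-hand side converges too. For $f=1$ we obtain
\[
\lim_{t\to\infty}\frac{t\,\E|S_t|}{\chi(R)}=\lim_{\eps\to0}v_*\frac{(1+\eps)^\alpha-1}\eps=\alpha v_*,
\]
while $\E|B_t|\sim v_*\chi(R)$.

On compact subsets of $\R^2\setminus\{0\}$, the functions $\phi_t$ are uniformly bounded by \eqref{eq:dominate}, and asymptotically equicontinuous by Lemma \ref{lem:space}. Every sequence thus has a subsequence converging locally uniformly to a continuous function $\phi$. The convergence just proved determines $\int f\phi$ for all compactly supported $f$, so $\phi$ is unique. By \eqref{eq:dominate}, $\phi_t(y)\leq C|y|^{-7/4}e^{-c|y|}$, which is integrable on $\R^2$. Hence $\int\phi=\alpha v_*$.
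\end{proof}

\section{Application to the \texorpdfstring{$\mathrm{CLE}_6$}{CLE6} gasket}\label{sec:CLE}

Fix $k$, and write $X_n=X_n^{(k)}$ and $X=X^{(k)}$. Let $o_n$ be a uniform site of $X_n$, and let $o$ be sampled from $\mu/\mu(X)$. The rescaled profile of $X_n$ is
\[
\ell_n(u)=\frac{q(n)}{n^2\pi_1(n)}\,\#\big\{x\in X_n\text{ at graph distance }\lfloor uq(n)\rfloor\text{ from }o_n\big\},\qquad u\in\R .
\]

\begin{thm}\label{thm:profile}
Almost surely, the function $u\mapsto\mu\{x\in X:d(o,x)\leq u\}$ is absolutely continuous. If $\ell$ denotes its derivative, then $\ell_n\to\ell$ in law in $L^1(\R)$.
\end{thm}

\begin{proof}
For a finite measure $\nu$ on $\R$, let $T_\eps\nu(u)=\eps^{-1}\nu([u,u+\eps])$. We identify functions with measures. We first show that
\begin{equation}\label{eq:L1}
\lim_{\eps\to0}\limsup_{n\to\infty}\E\big[1\wedge\|\ell_n-T_\eps\ell_n\|_1\big]=0 .
\end{equation}
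For $y\in P_n$, let $\ell_{n,y}$ be the profile of the cluster of $y$ in $P_n$, seen from $y$ and rescaled as above. By \eqref{eq:GHP}, for $K$ large, with probability close to $1$ the cluster $X_n$ has at least $n^2\pi_1(n)/K$ sites and graph diameter at most $(K-1)q(n)$. So it suffices to show, for fixed $K$, that
\[
\frac1{n^2\pi_1(n)}\sum_{y\in P_n}\E\|\ell_{n,y}-T_\eps\ell_{n,y}\|_{L^1[-1,K]}
\]
vanishes as $n\to\infty$ and then $\eps\to0$. By colour symmetry we need only consider open clusters.

Let $r=\lfloor\eta n\rfloor$. Discard the pairs $(y,x)$ with $|x-y|\leq2r$, and those for which $\Lambda_r(x)$ or $\Lambda_r(y)$ is not contained in $P_n$. Each connected pair contributes at most $2(n^2\pi_1(n))^{-2}$, and $\P(x\lr y)\leq C\pi_1(|x-y|)^2$. So the discarded pairs contribute at most $C\eta$. For each $y$, the remaining sites $x$ split into $O(\eta^{-2})$ sets to which Lemma \ref{lem:L2} applies with $\Omega=P_n$. They contribute at most $C(K,\eta)(\eps+1/q(n))^c$ in total. This proves \eqref{eq:L1}.

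Let $\nu$ be the image of $\mu$ under $d(o,\cdot)$. By \eqref{eq:GHP}, the measures $\ell_n(u)\mathrm du$ converge in law to $\nu$ for the weak topology. Each $T_\eps$ is continuous from this topology to $L^1(\R)$. Hence $(T_\eps\ell_n,T_{\eps'}\ell_n)$ converges in law to $(T_\eps\nu,T_{\eps'}\nu)$. By \eqref{eq:L1}, the family $T_\eps\nu$ is Cauchy in probability in $L^1(\R)$ as $\eps\to0$. Call its limit $\ell$. Since $T_\eps\nu\to\nu$ weakly, $\nu=\ell(u)\mathrm du$ almost surely. Using \eqref{eq:L1} once more gives $\ell_n\to\ell$ in law.
\end{proof}

\section*{Appendix}

We prove the elementary lemma behind \eqref{eq:key}, and then Lemma \ref{lem:balls}.

\begin{lem}\label{lem:min}
Let $L_1,\dots,L_m$ be independent, each distributed as a tent of width $w$. Let $\mathcal I$ be a non-empty family of non-empty subsets of $\{1,\dots,m\}$, and let $c_I\in\Z$. Put $Y_I=c_I+\sum_{i\in I}L_i$ and $F=\min_{I\in\mathcal I}Y_I$. Then for all $t\in\Z$,
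\[
\P(F=t)\leq C(m)/w,\qquad|\P(F=t+1)-\P(F=t)|\leq C(m)/w^2 .
\]
\end{lem}

\begin{proof}
Conditioning on all variables but one gives $\P(Y_I=t)\leq4/w$, whence the first bound. If $I\neq I'$, the indicator vectors of $I$ and $I'$ are linearly independent. So there are two indices $i,j$ such that, given the other variables, $(Y_I,Y_{I'})$ determines $(L_i,L_j)$. Hence, for all $t,t'$,
\begin{equation}\label{eq:ties}
\P(Y_I=t,\ Y_{I'}=t')\leq16/w^2 .
\end{equation}
It follows that
\[
\P(F=t)=\sum_I\P(Y_I=t,\ Y_{I'}>t\text{ for all }I'\neq I)+O(w^{-2}).
\]
Fix $I$ and $i\in I$. Let $E_t$ be the event that $Y_{I'}>Y_I$ for all $I'\neq I$ containing $i$, and that $Y_{I'}>t$ for all $I'$ not containing $i$. The term of index $I$ equals $\P(Y_I=t,E_t)$. Since $E_t$ does not involve $L_i$,
\[
|\P(Y_I=t+1,E_t)-\P(Y_I=t,E_t)|\leq4/w^2 .
\]
On $E_t\setminus E_{t+1}$ some $I'\neq I$ has $Y_{I'}=t+1$. By \eqref{eq:ties}, replacing $E_t$ by $E_{t+1}$ in the first probability costs $O(w^{-2})$.
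\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:balls}]
Let $V(t)=\E|B_t|$. Let $\psi$ be a continuous probability density supported in $[1/3,2/3]^2$. For $0<u\leq\infty$ set
\[
v_n(f,u)=\frac1{n^2\chi(n)}\sum_{x,y\in P_n}\psi\Big(\frac yn\Big)f\Big(\frac{x-y}n\Big)\P\big(D_{P_n}(y,x)\leq uq(n)\big),
\]
where for $u=\infty$ the event is that the distance is finite.

\textit{Convergence in a box.} By colour symmetry, $2v_n(f,u)$ is the mean of a sum over $k$ of double integrals against the rescaled counting measure of $X_n^{(k)}$. The clusters of diameter less than $\eps n$ contribute at most $C\chi(\eps n)/\chi(n)\leq C\eps^{7/4}$ to the mean. The other clusters are tight in number, and their total contribution is bounded in $L^2$ by \eqref{eq:moments}. So \eqref{eq:GHP} shows that $v_n(f,u)$ converges to the corresponding quantity $v(f,u)$ for the gaskets. This holds for all $u$ outside a countable set $\mathcal N\subset(0,\infty)$, the discontinuities of $v(u):=v(1,u)$. By RSW and FKG, $v(\infty)>0$. A compact space is covered by finitely many sets of diameter less than $u$, so $v(u)>0$ for all $u>0$.

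\textit{Comparison with the plane.} An open path of length at most $t$ from $0$ to $x$ provides arms from both points to distance $|x|/4$, and a crossing of $A(|x|/4,|x|/2)$. By Lemma \ref{lem:apriori}(ii),
\[
\P(D(0,x)\leq t)\leq C\pi_1(|x|)^2e^{-c|x|/R_t}.
\]
Hence $V(t)\leq C\chi(R_t)$. The positivity of $v$ gives $V(q(n))\geq c\chi(n)$. Therefore $V(t)\asymp\chi(R_t)$.

If the path leaves $\Lambda_{n/4}$ and $|x|\leq n/20$, we use its crossing of $A(n/8,n/4)$ instead, and obtain the bound $C\pi_1(|x|)^2e^{-cn/R_t}$. Summing over $x$, the mean number of sites joined to $0$ by an open path of length at most $t$ that leaves $\Lambda_{n/4}$ is at most $Ce^{-cn/R_t}V(t)$. If $t=uq(n)$, Lemma \ref{lem:apriori}(iii) shows that $\liminf_nn/R_t\to\infty$ as $u\to0$. So there is $\eps(u)$, tending to $0$ with $u$, such that for small $u$ and large $n$,
\begin{equation}\label{eq:boxplane}
\Big|\sum_xf(x/n)\P\big(D(0,x)\leq uq(n)\big)-\chi(n)v_n(f,u)\Big|\leq\eps(u)\|f\|_\infty V(uq(n)).
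\end{equation}
In particular, for small $u\notin\mathcal N$, all limit points of $V(uq(n))/\chi(n)$ are within a factor $1+O(\eps(u))$ of $v(u)$.

\textit{Regular variation.} We adapt the classical sequential criterion for monotone functions; see \cite{BGT}. Fix $\lambda>1$, and take $u$ small with $u,\lambda u\notin\mathcal N$. Given $t$, let $n$ be the largest integer with $uq(n)\leq t$. Then
\[
\frac{V(\lambda uq(n))}{V(uq(n+1))}\leq\frac{V(\lambda t)}{V(t)}\leq\frac{V(\lambda uq(n+1))}{V(uq(n))} .
\]
Since $\chi(n+1)\sim\chi(n)$, all limit points of $V(\lambda t)/V(t)$ are within a factor $1+O(\eps(u)+\eps(\lambda u))$ of $v(\lambda u)/v(u)$. Letting $u\to0$ shows that $V(\lambda t)/V(t)$ has a finite positive limit. Thus $V$ is regularly varying. Its index is $\alpha$, because $V(q(n))\asymp\chi(n)$ and $q(n)=n^{\beta+o(1)}$.

Now $V(q(n))\sim u^{-\alpha}V(uq(n))$. Letting $u\to0$ again, we see that $V(q(n))/\chi(n)$ has a limit $v_*\in(0,\infty)$. Inverting $V$ shows that $q$ is regularly varying with index $\beta$. The statement for $f=1$ follows as well.

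For general $f$, the case $f=1$ allows us to replace $t_n$ by any equivalent sequence. Take $\lambda$ large with $u'=u\lambda^{-\beta}\notin\mathcal N$. Let $N=\lfloor\lambda n\rfloor$, so that $t_n\sim u'q(N)$. Apply \eqref{eq:boxplane} at scale $N$ and level $u'$ to the function $f(\lambda\,\cdot)$. The rounding of $N$ is harmless, by the Lipschitz property of $f$ and the exponential bound above. All limit points of the sequence in the lemma then lie within $\eps(u')\|f\|_\infty v_*u^\alpha$ of $\lambda^{43/24}v(f(\lambda\,\cdot),u')$. Letting $\lambda\to\infty$ proves that it converges.
\end{proof}

\end{document}
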